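\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4,times,amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{\sc Theorem}
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{\sc Remark}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\begin{center}
{\LARGE A Matom\"aki--Radziwi\l\l{} theorem on ${\rm GL}_2$ and the large sieve for cusp forms with multiplicative coefficients}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
\noindent We show that the large sieve inequality for holomorphic cusp forms can be improved when its coefficients are multiplicative, as soon as the length of the sum exceeds the size of the family by a factor tending to infinity. For the family of all forms of level one and weight at most $K$, this holds after boundedly many forms are removed. For almost every weight, and almost every prime level, no form has to be removed. It follows that in almost every weight all cusp forms, whether or not they are Hecke eigenforms, are uniformly orthogonal to the M\"obius function in the same range.
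\end{abstract}

\bigskip\bigskip

Let $\cH_k$ be the set of normalized Hecke cusp forms of weight $k$ for ${\rm SL}_2(\mathbb{Z})$, and let $\cH(K)$ be the union of the $\cH_k$ with $k\leq K$. These sets have about $k/12$ and $K^2/48$ elements. Write $\lambda_f(n)$ for the Hecke eigenvalues of $f$, scaled so that $|\lambda_f(p)|\leq 2$, and $R_f$ for the mean value of $\lambda_f(n)^2$. The correlation of an arithmetic function $g$ with a family $\cF$ of such forms is measured by
\[
V(\cF,N)=\sum_{f\in\cF}\frac{1}{R_f}\Big|\sum_{n\leq N}g(n)\lambda_f(n)\Big|^2 .
\]
When $g$ is bounded in mean square and $\cF$ is $\cH_k$ or $\cH(K)$, the large sieve for cusp forms, which goes back to Deshouillers and Iwaniec [D-I], gives $V(\cF,N)\ll N^2+|\cF|N$. The term $N^2$ is unavoidable, because $g$ may be any linear combination of the $\lambda_f$. A multiplicative function, however, should not resemble such a combination unless it resembles one of the individual forms. For multiplicative $g$ one therefore expects $V(\cF,N)=o(N^2)$, apart from the contribution of a few forms, whenever $N/|\cF|\to\infty$.

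On ${\rm GL}_1$ this expectation has been confirmed. For the characters $n^{it}$ with $|t|\leq T$, it is the estimate behind the theorem of Matom\"aki and Radziwi\l\l{} [M-R] on multiplicative functions in intervals of length $N/T$. For the Dirichlet characters modulo $q$, the role of a bounded set of exceptional characters was brought out by Balog, Granville and Soundararajan [B-G-S] and by Granville, Harper and Soundararajan [G-H-S] when $N$ is a power of $q$. The full range $N/q\to\infty$ was reached by Klurman, Mangerel and Ter\"av\"ainen [K-M-T] for all $q$ outside a sparse set. Mangerel [Ma] has allowed $g$ to come from a cusp form, but the family there is still the $n^{it}$.

In this paper we take up the problem for families on ${\rm GL}_2$. For a general multiplicative $g$ we know of no earlier improvement of the large sieve bound near $N=|\cF|$. The argument of [M-R] has two halves. The first discards all but a sparse set of characters, and it can be adapted to Hecke eigenvalues. The second disposes of that set using cancellation in $\sum n^{it}$ for sums much shorter than $T$, together with the Vinogradov--Korobov zero-free region. On ${\rm GL}_2$ the zeta function is replaced by the Rankin--Selberg $L$-functions $L(s,f\times f')$. Their convexity bound gives cancellation only in sums {\it longer} than the family, and no comparably wide zero-free region is known for them. (The zero-free half-planes announced in 2026 concern Hecke characters; see the account in [So].)

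Throughout, $g$ belongs to the class $\cM(B)$, where $B\geq1$, of multiplicative functions satisfying
\[
|g(p^\nu)|\leq(\nu+1)^B\qquad\text{and}\qquad\sum_{y<p\leq z}\frac{|g(p)|^2-1}{p}\leq B\quad\text{for all }1\leq y\leq z.
\]
This class contains every multiplicative function bounded by $1$. It also contains the eigenvalues of any fixed holomorphic newform if $B$ is large enough. Our main result is the following.

\bigskip

{\sc Theorem \ref{main}.} {\it Let $\epsilon>0$. There exist $H$ and $E$, depending only on $\epsilon$ and $B$, with the following property. For every $g\in\cM(B)$, every $K\geq 12$ and every $N\geq HK^2$, there is a set $\cE$ of at most $E$ forms such that}
\[
V(\cH(K)\setminus\cE,N)\leq\epsilon N^2 .
\]

\bigskip

To prove it we supply substitutes for the two missing ingredients. We get cancellation in $\sum\lambda_f(n)\lambda_{f'}(n)$ below the length $K^2$ by multiplying $f$ and $f'$ at two different points of the upper half plane, at distance $|\log(k/k')|$ from each other, and then applying the fourth moment bound of Blomer, Khan and Young [B-K-Y]. This gives sparse subfamilies a better large sieve than the whole family (Proposition \ref{sparse}). In place of a zero-free region we extract two prime factors from $n$, as in the proof of Hal\'asz's theorem in [G-H-S]. It then suffices to know that only boundedly many forms correlate with $g$ on a long range of primes (Lemma \ref{primes}).

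In a single weight or level one can usually do without exceptional forms. Let $\cH_k(q)$ denote the set of normalized newforms of weight $k$ on $\Gamma_0(q)$.

\bigskip

{\sc Theorem \ref{typical}.} {\it Let $g\in\cM(B)$, $0<\delta<1$ and $16\leq H\leq\exp((\log K)^{1/10})$. The bound
\[
V(\cH_k(q),N)\ll N^2\,\frac{\log\log H}{\log H}\qquad\text{for all }N\geq Hkq
\]
holds when $q=1$ for all but $O(K^\delta)$ even weights $k\leq K$. When $k$ is fixed and even, it holds for all but $O(K^\delta)$ primes $q\leq K$. The implied constants depend on $B$ and $\delta$, and in the second case on $k$.}

\bigskip

By duality this is a statement about every cusp form of weight $k$ at once, which we record as Corollary \ref{dual}. A saving is possible only if $H\to\infty$, as Remark \ref{sharp} shows. For the exceptional weights we obtain less, namely the conclusion of Theorem \ref{main} in the range $N\geq k^{1+\delta}$.

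\section{\rm Preliminaries on cusp forms and multiplicative functions}

We collect here the notation and the standard estimates used below. The level $q$ is always $1$ or a prime, and it is $1$ unless we say otherwise. Implied constants may depend on $B$.

\bigskip

{\it Hecke eigenvalues.} A form $f\in\cH_k(q)$ has the expansion $f(z)=\sum\lambda_f(n)n^{(k-1)/2}e(nz)$. The $\lambda_f(n)$ are real, Deligne's bound gives $|\lambda_f(n)|\leq\tau(n)$, and for $(d,q)=1$
\begin{equation}\label{hecke}
\lambda_f(d)\lambda_f(m)=\sum_{v\mid(d,m)}\lambda_f(dm/v^2).
\end{equation}

{\it Rankin--Selberg series.} Put $D(s)=D(s;f,f')=\sum\lambda_f(n)\lambda_{f'}(n)n^{-s}$. When $f=f'$ this series has a simple pole at $s=1$ with residue $R_f$, and the mean of $y^k|f(z)|^2$ over $\Gamma_0(q)\backslash\mathbb{H}$ is $R_f\Gamma(k)(4\pi)^{-k}$.

For $f,f'\in\cH(K)$ we have $D(s)=L(s,f\times f')/\zeta(2s)$, and there is no other pole in ${\rm Re}(s)\geq1/2$. The convexity bound [I-K, Chapter 5] gives
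\begin{equation}\label{convex}
D(s)\ll_\epsilon K^{1+\epsilon}|s|^2\qquad({\rm Re}(s)\geq1/2,\ |s-1|\geq1/4).
\end{equation}
Moreover
\begin{equation}\label{residue}
K^{-\epsilon}\ll_\epsilon R_f\ll_\epsilon K^\epsilon,
\end{equation}
the lower bound being due to Hoffstein and Lockhart [H-L].

\bigskip

{\it Mean squares.} Shiu's theorem [Sh] states that if $h$ is multiplicative and $0\leq h(n)\leq\tau(n)^C$, then for $x^{1/3}\leq x'\leq x$
\[
\sum_{x-x'<n\leq x}h(n)\ll_C x'\exp\Big(\sum_{p\leq x}\frac{h(p)-1}{p}\Big).
\]
Let $g^*$ be the multiplicative function with $g^*(p)=|g(p)|$ and $g^*(p^\nu)=(\nu+1)^B$ for $\nu\geq2$. Then $|g|\leq g^*$ and $g^*\in\cM(B)$. Shiu's theorem gives
\begin{equation}\label{shiu}
\sum_{x-x'<n\leq x}g^*(n)^2\ll x',\qquad\qquad
\sum_{\substack{n\leq x\\ p\mid n\Rightarrow p\notin(y,y^A]}}g^*(n)^2\ll\frac{x}{A}\quad(2\leq y\leq y^A\leq x).
\end{equation}
Let $\omega(n)$ count the prime factors of $n$ in a given interval $(P,2P]$, and let $v$ be a prime or a product of two distinct primes. Then for $x\geq1$
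\begin{equation}\label{shiu2}
\sum_{n\leq x}g^*(n)^2e^{\omega(n)}\ll x,\qquad\qquad\sum_{n\leq x}g^*(v^2n)^2\ll x.
\end{equation}
The first bound is again Shiu's theorem. The second follows from (\ref{shiu}) on splitting off the part of $n$ composed of primes dividing $v$.

\bigskip

{\it Norms on families.} For a function $U$ on a family $\cF$ we write $\|U\|_\cF^2=\sum_{f\in\cF}R_f^{-1}|U(f)|^2$. A finitely supported sequence $a$ defines the function $\hat a(f)=\sum a(n)\lambda_f(n)$. We put
\[
S(f)=\sum_{n\leq N}g(n)\lambda_f(n),
\]
so that $V(\cF,N)=\|S\|_\cF^2$. We say that $\cF$ satisfies ${\rm LS}(\Delta)$ if
\[
\|\hat a\|_\cF^2\ll(X+\Delta)\sum_n|a(n)|^2
\]
for all $X\geq1$ and all $a$ supported on $[1,X]$, with an absolute implied constant. By duality this is equivalent to
\begin{equation}\label{lsdual}
\sum_{n\leq X}|b(n)|^2\ll X+\Delta\qquad\text{whenever}\quad b=\sum_{f\in\cF}c_fR_f^{-1/2}\lambda_f,\quad\sum_f|c_f|^2=1.
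\end{equation}

\section{\rm Large sieve inequalities}

Since $N/|\cF|$ may grow arbitrarily slowly, we need the large sieve without the customary factor $X^\epsilon$. Lemma \ref{ls} provides it. Lemma \ref{pair} bounds the correlation of two forms in a sum shorter than $K^2$, and Proposition \ref{sparse} deduces a stronger inequality for sparse families. The section ends with Lemma \ref{primes}, which concerns sums over primes.

Let $G={\rm SL}_2(\mathbb{R})$ and $\Gamma={\rm SL}_2(\mathbb{Z})$, and give $\Gamma\backslash G$ total mass one. Write $n(x)$ and $\bar n(u)$ for the upper and lower unipotent matrices, and $a(y)={\rm diag}(y^{1/2},y^{-1/2})$.

\begin{lemma}\label{ls}
The family $\cH_k(q)$ satisfies ${\rm LS}(kq)$, and $\cH(K)$ satisfies ${\rm LS}(K^2)$.
\end{lemma}

\begin{proof}
We verify (\ref{lsdual}). The first case is classical. The function
\[
F(z)=\Big(\frac{(4\pi y)^k}{\Gamma(k)}\Big)^{1/2}\sum_n b(n)n^{(k-1)/2}e(nz)
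\]
has mean square one on $\Gamma_0(q)\backslash\mathbb{H}$. With $Y=k/(8\pi X)$ we have
\[
\int_Y^\infty\!\!\int_0^1|F|^2\,\frac{dx\,dy}{y^2}=\frac{4\pi}{\Gamma(k)}\sum_n|b(n)|^2\int_{4\pi nY}^\infty t^{k-2}e^{-t}\,dt\gg\frac1k\sum_{n\leq X}|b(n)|^2.
\]
The region of integration covers the quotient at most $1+10/(qY)$ times [I, Lemma 2.10], and the quotient has area $O(q)$. The left side is therefore $O(q+X/k)$.

For $\cH(K)$ we take the same bump function in every Kirillov model, a choice of vector familiar from [V]. The representation of $G$ generated by $f\in\cH_k$ has Kirillov model $L^2(\mathbb{R}^+,dy/y)$; see [J-L]. Each $\xi\in C_c^\infty(\mathbb{R}^+)$ corresponds to a smooth function $\phi_f$ on $\Gamma\backslash G$ with
\[
\phi_f(n(x)a(y))=R_f^{-1/2}\sum_n\frac{\lambda_f(n)}{\sqrt n}\,\xi(ny)e(nx),\qquad\|\phi_f\|=\|\xi\|.
\]
(The constant is checked on the lowest weight vector $y^{k/2}e^{-2\pi y}$.) The Casimir equation shows that the generator $\mathcal{Y}$ of the group $\bar n(u)$ acts by
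\[
\mathcal{Y}\xi=\frac{1}{2\pi iy}\Big(\frac k2\Big(\frac k2-1\Big)\xi-y^2\xi''\Big).
\]
Fix $\xi\neq0$ supported in $[1,2]$ and put $\Phi=\sum c_f\phi_f$. Distinct forms generate orthogonal representations, so $\|\Phi\|\ll1$ and $\|\mathcal{Y}\Phi\|\ll K^2$. By Parseval,
\[
\sum_{n\leq X}|b(n)|^2\ll\int_{1/X}^\infty\int_0^1|\Phi(n(x)a(y))|^2\,\frac{dx\,dy}{y^2}.
\]
Let $\eta=(X+K^2)^{-1}$. For every $\mathbf{x}\in G$,
\[
|\Phi(\mathbf{x})|^2\leq\int_0^\eta\Big(\frac2\eta|\Phi(\mathbf{x}\bar n(u))|^2+2\eta|\mathcal{Y}\Phi(\mathbf{x}\bar n(u))|^2\Big)du .
\]
In the coordinates $n(x)a(y)\bar n(u)$, Haar measure is a constant multiple of $y^{-2}dx\,dy\,du$. The set where $0\leq x<1$, $y\geq1/X$ and $0\leq u\leq\eta$ injects into $\Gamma\backslash G$. Indeed, an element of $\Gamma$ carrying one of its points to another has lower left entry $(u'-u)/\sqrt{yy'}$. This is less than $1$ in modulus and so vanishes, and the two points then coincide. We conclude that $\sum_{n\leq X}|b(n)|^2\ll\eta^{-1}+\eta K^4\ll X+K^2$.
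\end{proof}

The next lemma rests on Bessel's inequality for a product of two automorphic forms, a device used systematically by Bernstein and Reznikov [B-R].

\begin{lemma}\label{pair}
Let $f,f'\in\cH(K)$ have weights at least $K^{9/10}$. For $X\geq1$,
\[
\sum_n\lambda_f(n)\lambda_{f'}(n)e^{-n/X}=\delta_{f,f'}R_fX+O_\epsilon(X^{1/2}K^{14/15+\epsilon}).
\]
\end{lemma}

\begin{proof}
Let the weights of $f$ and $f'$ be $k\geq l$, and put $r=l/k$ and $h=(k+l)/2$. With $j$ the usual automorphy factor, the function
\[
F(\mathbf{x})=\Big(\frac{(4\pi)^k}{\Gamma(k)R_f}\Big)^{1/2}j(\mathbf{x},i)^{-k}f(\mathbf{x}i)
\]
is a unit vector in $L^2(\Gamma\backslash G)$. The main theorem of [B-K-Y] states that $\|F\|_4^4\ll_\epsilon k^{1/3+\epsilon}$. Define $F'$ in the same way, and set
\[
\Phi(\mathbf{x})=F(\mathbf{x})\overline{F'(\mathbf{x}a(r))}.
\]
Right translation preserves the $L^4$ norm, so $\|\Phi\|^2\ll(kl)^{1/6+\epsilon}$.

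Let $\kappa_\theta$ be the rotation with bottom row $(-\sin\theta,\cos\theta)$. Put
\[
j_\theta=\cos\theta-ir\sin\theta,\qquad w_\theta=1+i\,\overline{\kappa_\theta(ir)},
\]
where $\kappa_\theta$ acts by a M\"obius transformation. Then $w_\theta=1+r+O(|\theta|)$. Since $\kappa_\theta$ fixes $-i$, we also have $|w_\theta|=|\kappa_\theta(ir)-\kappa_\theta(-i)|=(1+r)/|j_\theta|$. The Fourier expansions give
\[
\int_0^1\Phi(n(x)a(y)\kappa_\theta)\,dx=C_\theta\sum_n\lambda_f(n)\lambda_{f'}(n)n^{h-1}y^he^{-2\pi nyw_\theta},
\]
where
\[
C_\theta=\frac{(4\pi)^hr^{l/2}e^{ik\theta}\,\overline{j_\theta}^{\,-l}}{(\Gamma(k)\Gamma(l)R_fR_{f'})^{1/2}}.
\]
The integral of this constant term against $y^{s-2}dy$ is $D(s)\Upsilon(s,\theta)$, with
\[
\Upsilon(s,\theta)=C_\theta\,\Gamma(h+s-1)(2\pi w_\theta)^{1-h-s}.
\]
By unfolding and analytic continuation, the integrals of $\Phi$ against the Eisenstein series of the various even weights are, up to a fixed constant, the Fourier coefficients in $\theta$ of $D(s)\Upsilon(s,\theta)$. Bessel's inequality for the continuous spectrum of $L^2(\Gamma\backslash G)$, followed by Parseval in $\theta$, thus yields
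\begin{equation}\label{bessel}
\int_{-\infty}^\infty|D(\tfrac12+it)|^2\int_{-\pi/2}^{\pi/2}|\Upsilon(\tfrac12+it,\theta)|^2\,d\theta\,dt\ll(kl)^{1/6+\epsilon}.
\end{equation}

Suppose that $|t|\leq k^{1/2}$ and $|\theta|\leq k^{-1/2}$. The dependence of $|\Upsilon|$ on $\theta$ is through the factor $|j_\theta|^{(k-l-1)/2}e^{t\arg w_\theta}$, which is then $\gg1$. Stirling's formula gives $|\Gamma(h-\frac12+it)|\asymp h^{h-1}e^{-h}$, and $r^{l/2}(2/(1+r))^h=k^{k/2}l^{l/2}h^{-h}$. Hence
\[
|\Upsilon(\tfrac12+it,\theta)|\gg(R_fR_{f'})^{-1/2}(kl)^{1/4}k^{-1}.
\]
Inserting this in (\ref{bessel}) and using (\ref{residue}), we find
\[
\int_{|t|\leq\sqrt k}|D(\tfrac12+it)|^2dt\ll K^\epsilon k^{13/6}l^{-1/3}\leq K^{28/15+\epsilon}.
\]
The sum in the lemma is $(2\pi i)^{-1}\int_{(2)}D(s)\Gamma(s)X^sds$. Move the contour to ${\rm Re}(s)=1/2$. The range $|t|\leq\sqrt k$ is bounded by Cauchy's inequality, and the rest is negligible by (\ref{convex}) and the decay of $\Gamma(s)$.
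\end{proof}

\begin{prop}\label{sparse}
Every $\cU\subset\cH(K)$ with $|\cU|\leq K^{1/40}$ satisfies ${\rm LS}(K^{39/20})$.
\end{prop}

\begin{proof}
The forms of weight below $K^{9/10}$ satisfy ${\rm LS}(K^{9/5})$ by Lemma \ref{ls}, so we may remove them. For $b$ as in (\ref{lsdual}), Lemma \ref{pair} and (\ref{residue}) give
\[
\sum_n|b(n)|^2e^{-n/X}=X+O(|\cU|X^{1/2}K^{14/15+\epsilon}).
\]
Since $\frac1{40}+\frac{14}{15}<\frac{39}{40}$, the right side is $O(X+K^{39/20})$.
\end{proof}

The last lemma of this section is of the kind that underlies log-free zero density estimates. Compare Kowalski and Michel [K-M] and, for Selberg's sieve applied to Rankin--Selberg coefficients, Soundararajan and Thorner [S-T].

\begin{lemma}\label{primes}
Let $\eta,\epsilon,T>0$, $N\geq K$ and $N^\eta=y<z\leq N$. The number of $f\in\cH(K)$ such that
\[
\max_{|t|\leq T}\Big|\sum_{y<p\leq z}\frac{g(p)\lambda_f(p)}{p^{1+it}}\Big|\geq\epsilon
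\]
is bounded in terms of $\eta$, $\epsilon$, $T$ and $B$.
\end{lemma}

\begin{proof}
Implied constants may depend on these four parameters. Since $|\cH(K)|\leq N^2$, we may take $N$ large.

We first construct sieve weights. Let $D_p(s)$ be the Euler factor of $D(s)$, and for $f=f'$ put $Z_p=D_p(1)$. Then $0<Z_p-1\ll1/p$. For squarefree $d$, the terms of $D(s)$ with $d\mid n$ sum to $D(s)\prod_{p\mid d}(1-D_p(s)^{-1})$. A shift of contour to ${\rm Re}(s)=3/4$, with (\ref{convex}), gives
\begin{equation}\label{twisted}
\sum_{d\mid n}\lambda_f(n)\lambda_{f'}(n)n^{-it}e^{-n/X}=\delta_{f,f'}R_fX\prod_{p\mid d}(1-Z_p^{-1})+O(N^2X^{3/4}).
\end{equation}
This holds for $d\leq N^2$ and $|t|\leq2T$, provided that $t=0$ when $f=f'$. Selberg's method [I-K, Chapter 6] supplies real $\rho_d$, supported on squarefree $d\leq y$, with $\rho_1=1$, $|\rho_d|\leq1$ and
\[
\sum_{d_1,d_2}\rho_{d_1}\rho_{d_2}\prod_{p\mid d_1d_2}(1-Z_p^{-1})=\frac1{G_f},\qquad G_f=\sum_{d\leq y}\mu(d)^2\prod_{p\mid d}(Z_p-1).
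\]

We claim that $G_f\gg R_f\log N$. Let $y_0$ be a small fixed power of $y$, and weight the squarefree $d$ composed of primes up to $y_0$ by $\prod_{p\mid d}(Z_p-1)$. The mean of $\log d$ is $O(\log y_0)$, which is at most $\frac12\log y$. Markov's inequality therefore gives
\[
G_f\geq\frac12\prod_{p\leq y_0}Z_p\gg D(\sigma),\qquad\sigma=1+\frac1{\log N}.
\]
The coefficients of $D(s;f,f)$ are non-negative, so (\ref{twisted}) with $d=1$ and (\ref{residue}) show that
\[
\Gamma(\sigma)D(\sigma)\geq\int_{N^{100}}^\infty\sum_n\lambda_f(n)^2e^{-n/X}\frac{dX}{X^{\sigma+1}}\gg R_f\log N.
\]
This proves the claim.

Now let $\cE$ be the set of forms to be counted, and for $f\in\cE$ let $t_f$ attain the maximum. Put $\nu_f(n)=\sum_{d\mid n}\rho_d$. For unimodular numbers $c_f$ define
\[
\beta(n)=\sum_{f\in\cE}c_f\nu_f(n)\lambda_f(n)n^{-it_f}.
\]
Expanding the square and using (\ref{twisted}) and the claim, we obtain for $X\geq N^{100}$
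\begin{equation}\label{beta}
\sum_n|\beta(n)|^2e^{-n/X}\ll\frac{|\cE|X}{\log N}+|\cE|^2N^4X^{3/4}\ll\frac{|\cE|X}{\log N}.
\end{equation}

Raise the prime sum to the power $u=\lceil100/\eta\rceil$. Tuples with a repeated prime contribute $O(1/y)$. The others contribute $\sum a(n)\lambda_f(n)n^{-1-it_f}$, where $a$ is bounded and independent of $f$. It is supported on integers in $(N^{100},N^u]$ with no prime factor up to $y$, and on these $\nu_f(n)=1$. For a suitable choice of the $c_f$, then,
\[
\frac{\epsilon^u}2|\cE|\leq\Big|\sum_n\frac{a(n)\beta(n)}n\Big|\leq\Big(\sum_n\frac{|a(n)|^2}n\Big)^{1/2}\Big(\sum_{N^{100}<n\leq N^u}\frac{|\beta(n)|^2}n\Big)^{1/2}.
\]
The first factor is $O(1)$ because $\sum_{y<p\leq N}1/p\ll1$. The second is $O(|\cE|^{1/2})$, by (\ref{beta}) applied to $O(\log N)$ dyadic ranges. Hence $|\cE|\ll1$.
\end{proof}

\section{\rm Reduction to a sparse family}

We now adapt the first half of the method of [M-R]. Lemma \ref{factor} separates one or two prime factors from $n$, and Lemma \ref{power} controls high powers of a sum over primes. Both must allow for the terms $v>1$ in (\ref{hecke}), which have no counterpart for characters. Proposition \ref{ladder} and Lemma \ref{few} then show that all but a sparse set of forms contribute little, and Theorem \ref{typical} follows.

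Let $y\geq A\geq3$ and $r\in\{1,2\}$. Write $\cP_1$ and $\cP_2$ for the sets of primes in $(y,y^A]$ and $(y^A,y^{A^2}]$, and $\omega_i(n)$ for the number of primes of $\cP_i$ dividing $n$. Let $\mathcal{D}$ be the set of products $p_1\cdots p_r$ with $p_i\in\cP_i$. Define
\[
Q_P(f)=\sum_{\substack{d\in\mathcal{D}\\ P<d\leq(1+1/A)P}}g(d)\lambda_f(d),\qquad
M_P(f)=\sum_{m\leq N/P}\frac{g(m)\lambda_f(m)}{\prod_{i\leq r}(1+\omega_i(m))}.
\]
Sums over $P$ run through those points of a grid $P_0(1+1/A)^{\mathbb{Z}}$ for which the sum defining $Q_P$ is not empty. In this section $P_0=1$, except in Lemma \ref{factor}, where it is arbitrary.

\begin{lemma}\label{factor}
Suppose that $\cF$ satisfies ${\rm LS}(\Delta)$, that $N\geq\Delta$ and $y^{A^r}\leq N^{1/10}$, and that the level is prime to every element of $\mathcal{D}$. Then
\[
\Big\|S-\sum_PQ_PM_P\Big\|_\cF^2\ll\frac{N^2}A+N\Delta\frac{(\log A)^2}{\log y}.
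\]
\end{lemma}

\begin{proof}
The pairs $(d,m)$ occurring in $\sum Q_PM_P$ include all those with $dm\leq N$, and all of them have $dm\leq(1+1/A)N$. By (\ref{hecke}) we have $\sum_PQ_PM_P=\sum_v\hat a_v$, where $a_v(n)$ is the sum of
\[
\frac{g(d)g(m)}{\prod_i(1+\omega_i(m))}
\]
over the occurring pairs with $dm=v^2n$ and $v\mid(d,m)$. There are at most $\prod_i\omega_i(v^2n)$ such pairs. Each has $1+\omega_i(m)\geq\omega_i(v^2n)$ and $|g(d)g(m)|\leq4^Bg^*(dm)$. Therefore
\[
|a_v(n)|\leq4^Bg^*(v^2n).
\]

Consider first $v=1$. If $n\leq N$ has a prime factor in each $\cP_i$ with $i\leq r$, and is not divisible by $p^2$ for any $p>y$, then $a_1(n)=g(n)$. This is Ramar\'e's identity. By (\ref{shiu}) and (\ref{shiu2}), the sum of $g^*(n)^2$ over all other $n\leq(1+1/A)N$ is $O(N/A+N/y)$. Hence $\|S-\hat a_1\|_\cF^2\ll N^2/A$.

Next put $a'=\sum_{v>1}a_v$, which is supported on $n\leq2N/y^2$. Each $v$ here divides an element of $\mathcal{D}$, so $\sum1/v\ll(\log A)^2$. As $v$ has no prime factor up to $y$, there are $O(x/\log y)$ values of $v$ up to $x$. Cauchy's inequality, (\ref{shiu2}) and partial summation give
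\[
\sum_n|a'(n)|^2\ll\sum_{v>1}\ \sum_{n\leq2N/v^2}\frac{(N/n)^{1/2}}{\log y}\,g^*(v^2n)^2\ll\frac{N(\log A)^2}{\log y}.
\]
Applying ${\rm LS}(\Delta)$ with $X=2N/y^2$ completes the proof.
\end{proof}

For the rest of this section $r=1$. Put $B_1=18\cdot4^B$.

\begin{lemma}\label{power}
Let $a$ be supported on $[1,X]$ with $|a|\leq g^*$, and let $\ell\geq1$. There is a sequence $a_\ell$, supported on $[1,X(2P)^\ell]$, such that $Q_P^\ell\,\hat a=\hat a_\ell$ on all forms whose level is not in $\cP_1$, and
\[
\sum_n|a_\ell(n)|^2\ll X(B_1\ell P/2)^\ell .
\]
\end{lemma}

\begin{proof}
Let $p$ run over the primes occurring in $Q_P$, and let $\omega(n)$ count those dividing $n$. By (\ref{hecke}) we may take $a_\ell=(T^++T^-)^\ell a$, where
\[
T^+b(n)=\sum_{p\mid n}g(p)b(n/p),\qquad T^-b(n)=\sum_pg(p)b(pn).
\]
Put $\gamma=\sum_p|g(p)|^2\leq4^BP$ and $|b|_t^2=\sum|b(n)|^2e^{t\omega(n)}$. For $0\leq t\leq1$, Cauchy's inequality gives
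\[
|T^+b|_t^2\leq e\gamma\sum_n(\omega(n)+1)|b(n)|^2e^{t\omega(n)},\qquad
|T^-b|_t^2\leq\gamma\sum_n\omega(n)|b(n)|^2e^{t\omega(n)}.
\]
Since $\omega+1\leq\ell e^{\omega/\ell}$, it follows that $|(T^++T^-)b|_t^2\leq9\gamma\ell\,|b|_{t+1/\ell}^2$. After $\ell$ steps we have $|a_\ell|_0^2\leq(9\gamma\ell)^\ell|a|_1^2$, and $|a|_1^2\ll X$ by (\ref{shiu2}).
\end{proof}

Following [M-R], we test each form on a sequence of ranges of primes. Fix $0<\alpha<1/2$, put $C=1000/\alpha$, and let $A\geq4CB_1$. For $j\geq1$ define
\[
A_j=Aj^2,\qquad y_1=A^C,\qquad z_j=y_j^{A_j},\qquad y_{j+1}=z_j^{C(j+1)^2},\qquad\alpha_j=\alpha\Big(1-\frac1{2j}\Big).
\]
The sums $Q_P$ and $M_P$ formed with $(y_j,A_j)$ in place of $(y,A)$ are said to be of {\it stage $j$}. There are at most $z_j$ values of $P$ at this stage, and they lie in $[y_j/2,z_j]$.

\bigskip

{\sc Definition.} A form $f$ is {\it $j$-small} if $|Q_P(f)|\leq P^{1-\alpha_j}$ for every $P$ of stage $j$.

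\begin{prop}\label{ladder}
Suppose that $\cF$ satisfies ${\rm LS}(\Delta)$ and that every $f\in\cF$ is $j$-small for some $j\leq J$. Suppose also that $N\geq z_1\Delta$ and $N\geq z_J^{10}$, and that the level is $1$ or exceeds $z_J$. Then $\|S\|_\cF^2\ll_\alpha N^2/A$.
\end{prop}

\begin{proof}
Let $\cT_j$ consist of those $f$ for which $j$ is the least such index. Apply Lemma \ref{factor} at stage $j$ to $\cT_j$. Since $\log y_j\geq(j!)^2C\log A$, the errors add up to $O(N^2/A+N\Delta\log A)$, which is $O(N^2/A)$. It therefore suffices to prove that
\begin{equation}\label{goal}
\sum_{P\text{ of stage }j}\|Q_PM_P\|_{\cT_j}\ll\frac N{Aj}.
\end{equation}

When $j=1$ we have $N/P\geq\Delta$, so $\|M_P\|_\cF\ll N/P$. The left side of (\ref{goal}) is then
\[
\ll N\sum_PP^{-\alpha/2}\ll NAy_1^{-\alpha/2}\leq N/A.
\]

Let $j\geq2$. Now $M_P$ may be too short for the large sieve, and we lengthen it by a power of a sum from the previous stage. Every $f\in\cT_j$ has $|Q_{P'}(f)|>P'^{\,1-\alpha_{j-1}}$ for some $P'$ of stage $j-1$. Put $\ell=\lceil\log P/\log P'\rceil$, so that $P\leq P'^{\,\ell}\leq PP'$. Lemma \ref{power} and ${\rm LS}(\Delta)$ give
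\begin{align}
\|M_P\|_{\cT_j}^2&\leq\sum_{P'}P'^{\,-2\ell(1-\alpha_{j-1})}\|Q_{P'}^\ell M_P\|_\cF^2\nonumber\\
&\ll\frac{N^2}{P^2}\sum_{P'}P'^{\,2\ell\alpha_{j-1}}(B_1\ell)^\ell
\leq\frac{N^2}{P^2}\,P^{2\alpha_{j-1}}z_{j-1}^2\max_{P'}(B_1\ell)^\ell.\label{amplified}
\end{align}
We have $\ell\leq4\log P/\log y_{j-1}\leq4CA^2j^6$, whence $B_1\ell\leq(Aj)^6$. It follows that
\[
\frac{\ell\log(B_1\ell)}{\log P}\leq\frac{24\log(Aj)}{\log y_{j-1}}\leq\frac{24j}{C((j-1)!)^2}\leq\frac\alpha{4j^2}.
\]
Also $z_{j-1}^2=y_j^{2/(Cj^2)}\ll P^{\alpha/(4j^2)}$ and $\alpha_j-\alpha_{j-1}\geq\alpha/(2j^2)$. As $|Q_P|\leq P^{1-\alpha_j}$ on $\cT_j$, the estimate (\ref{amplified}) yields $\|Q_PM_P\|_{\cT_j}\ll NP^{-\alpha/(4j^2)}$. Summing the geometric series in $P$, we bound the left side of (\ref{goal}) by a constant times
\[
NAj^4y_j^{-\alpha/(4j^2)}=NAj^4z_{j-1}^{-250}\ll\frac N{Aj}.\qedhere
\]
\end{proof}

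Suppose now that $K$ is large and $A\leq(\log K)^{1/10}$. Let $J$ be the least index with $\log y_J\geq\sqrt{\log K}$. Then $2\leq J\ll\log\log K$, and
\begin{equation}\label{zJ}
\log z_J\leq CA^2J^6\sqrt{\log K}\leq(\log K)^{3/4}.
\end{equation}
Let $\mathcal{G}$ be either $\cH(K)$ or, for a fixed even $k$, the union of the $\cH_k(q)$ over primes $z_J<q\leq K$. There is an absolute constant $\beta$ such that
\begin{equation}\label{longls}
\sum_{f\in\mathcal{G}}|\hat a(f)|^2\ll_\epsilon X^{1+\epsilon}\sum_n|a(n)|^2
\end{equation}
whenever $a$ is supported on $[1,X]$ and $X\geq K^\beta$. In the first case $\beta=2$ is admissible, by Lemma \ref{ls} and (\ref{residue}). In the second this is the large sieve inequality of Duke and Kowalski [D-K], with an implied constant depending on $k$.

\begin{lemma}\label{few}
For $K$ large in terms of $\alpha$ and $B$ (and of $k$ in the second case), at most $K^{3\alpha\beta}$ forms in $\mathcal{G}$ fail to be $J$-small.
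\end{lemma}

\begin{proof}
Let $P$ be of stage $J$ and put $\ell=\lceil\beta\log K/\log P\rceil$. Then $\ell\ll\sqrt{\log K}$, and $P^\ell=K^{\beta+o(1)}$ by (\ref{zJ}). Use Lemma \ref{power} with $X=1$, and then (\ref{longls}). The number of $f\in\mathcal{G}$ with $|Q_P(f)|>P^{1-\alpha}$ is
\[
\ll_\epsilon K^\epsilon P^{2\alpha\ell}(B_1\ell)^\ell=K^{2\alpha\beta+\epsilon+o(1)}.
\]
There are only $K^{o(1)}$ values of $P$, and $\alpha_J<\alpha$.
\end{proof}

\begin{thm}\label{typical}
Let $g\in\cM(B)$, $0<\delta<1$ and $16\leq H\leq\exp((\log K)^{1/10})$. The bound
\[
V(\cH_k(q),N)\ll N^2\,\frac{\log\log H}{\log H}\qquad\text{for all }N\geq Hkq
\]
holds when $q=1$ for all but $O(K^\delta)$ even weights $k\leq K$. When $k$ is fixed and even, it holds for all but $O(K^\delta)$ primes $q\leq K$. The implied constants depend on $B$ and $\delta$, and in the second case on $k$.
\end{thm}

\begin{proof}
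Take $\alpha=\delta/(3\beta)$ and $A=\log H/(C\log\log H)$. For bounded $H$ the assertion is contained in Lemma \ref{ls}, so we may suppose that $H$, and with it $A$ and $K$, is large. Then $z_1=A^{CA}\leq H$ and $A\leq(\log K)^{1/10}$.

Discard the weights, or levels, below $K^\delta$. Discard also those in which some form is not $J$-small; by Lemma \ref{few} there are at most $K^\delta$ of these. In view of Lemma \ref{ls} and (\ref{zJ}), Proposition \ref{ladder} applies to each remaining family with $\Delta=kq$.
\end{proof}

\begin{cor}\label{dual}
Let $g$, $\delta$ and $H$ be as in Theorem \ref{typical}. For all but $O(K^\delta)$ even weights $k\leq K$, the following holds. Let $\sum b(n)n^{(k-1)/2}e(nz)$ be any cusp form of weight $k$ for ${\rm SL}_2(\mathbb{Z})$, scaled so that $|b(n)|^2$ has mean value one. Then for $N\geq Hk$
\[
\sum_{n\leq N}g(n)b(n)\ll N\Big(\frac{\log\log H}{\log H}\Big)^{1/2}.
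\]
In particular this holds for the M\"obius function.
\end{cor}

\begin{proof}
By the Rankin--Selberg method, the normalization means that $b$ has the shape (\ref{lsdual}). Cauchy's inequality bounds the sum by $V(\cH_k,N)^{1/2}$.
\end{proof}

\section{\rm The exceptional forms}

It remains to treat the forms that are not $J$-small. By Proposition \ref{sparse}, their large sieve becomes effective at a length smaller than $N$ by a fixed power. This leaves room to remove from $n$ two primes, each as large as a small power of $N$, and at that size Lemma \ref{primes} applies. The use of two primes, one estimated pointwise and the other in mean square, is taken from [G-H-S].

\begin{prop}\label{end}
Let $\epsilon>0$ and $0<\delta\leq1$. Suppose that $\cU\subset\cH(K)$ satisfies ${\rm LS}(\Delta)$ and that $N\geq\max(\Delta^{1+\delta},K)$. There is a set $\cE$, of size bounded in terms of $\epsilon$, $\delta$ and $B$, such that $V(\cU\setminus\cE,N)\leq\epsilon N^2$.
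\end{prop}

\begin{proof}
Let $A$ be a large constant. We may suppose $N$ large in terms of $A$ and $\delta$, since otherwise we can take $\cE=\cU$. Define $y$ by $y^{A^2}=N^{\delta/10}$ and use Lemma \ref{factor} with $r=2$. Average the result over $1\leq P_0\leq1+1/A$ with respect to $dP_0/P_0$. This gives $\|S-S'\|_\cU^2\ll N^2/A$, where
\[
S'(f)=\frac1{\log(1+1/A)}\int_1^{N^{\delta/5}}Q_P(f)M_P(f)\,\frac{dP}P.
\]
Fix $A$ so that $\|S-S'\|_\cU^2\leq\epsilon N^2/4$. From now on implied constants may depend on $A$ and $\delta$.

In the range of integration $N/P\geq\Delta$, so $\|M_P\|_\cU\ll N/P$. By Cauchy's inequality, any $\cU'\subset\cU$ satisfies
\begin{equation}\label{cauchy}
\|S'\|_{\cU'}^2\ll N^2\log N\ \max_{f\in\cU'}\int_0^\infty|Q_P(f)|^2\,\frac{dP}{P^3}.
\end{equation}
Put $\Pi_i(t)=\sum_{p\in\cP_i}g(p)\lambda_f(p)p^{-1-it}$. For $s=1+it$ we have
\[
\int_0^\infty Q_P(f)P^{-s}\,\frac{dP}P=\Pi_1(t)\Pi_2(t)\,\frac{(1+1/A)^s-1}s.
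\]
Plancherel's formula therefore bounds the integral in (\ref{cauchy}) by a constant times $\int|\Pi_1\Pi_2|^2(1+t^2)^{-1}dt$.

Trivially $\Pi_1(t)\ll1$. For any real $t_0$, another application of Plancherel's formula, together with Chebyshev's estimate, gives
\[
\int_{t_0}^{t_0+1}|\Pi_2(t)|^2dt\ll\int_0^\infty\Big(\sum_{\substack{p\in\cP_2\\ x<p\leq ex}}\frac1p\Big)^2\frac{dx}x\ll\frac1{\log N}.
\]
Thus, for every $T\geq1$,
\[
\|S'\|_{\cU'}^2\ll N^2\Big(\frac1T+\max_{f\in\cU'}\ \max_{|t|\leq T}|\Pi_1(t)|^2\Big).
\]
Let $\cE$ be the set of forms with $\max_{|t|\leq T}|\Pi_1(t)|\geq T^{-1/2}$, and take $\cU'=\cU\setminus\cE$. If $T$ is a large enough constant, then $\|S'\|_{\cU'}^2\leq\epsilon N^2/4$, and so $\|S\|_{\cU'}^2\leq\epsilon N^2$. The size of $\cE$ is bounded by Lemma \ref{primes}.
\end{proof}

\begin{thm}\label{main}
Let $\epsilon>0$. There exist $H$ and $E$, depending only on $\epsilon$ and $B$, with the following property. For every $g\in\cM(B)$, every $K\geq12$ and every $N\geq HK^2$, there is a set $\cE$ of at most $E$ forms such that
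\[
V(\cH(K)\setminus\cE,N)\leq\epsilon N^2 .
\]
\end{thm}

\begin{proof}
Take $\alpha=1/240$. Choose $A$ so large that the bound of Proposition \ref{ladder} is at most $\epsilon N^2/2$, and put $H=z_1$. We may suppose $K$ large in terms of $\epsilon$ and $B$, since otherwise we can take $\cE=\cH(K)$.

Let $\cU$ be the set of forms in $\cH(K)$ that are not $J$-small. By Lemma \ref{ls} and Proposition \ref{ladder}, the forms outside $\cU$ contribute at most $\epsilon N^2/2$. Lemma \ref{few} gives $|\cU|\leq K^{1/40}$, so $\cU$ satisfies ${\rm LS}(K^{39/20})$ by Proposition \ref{sparse}. Proposition \ref{end}, with $\delta=1/39$ and with $\epsilon/2$ in place of $\epsilon$, finishes the proof.
\end{proof}

\begin{rmk}\label{sharp}
The set $\cE$ cannot be omitted from Theorem \ref{main}. If $g=\lambda_f$ for a fixed $f$, that form alone contributes $(R_f+o(1))N^2$.

Nor can Theorem \ref{typical} hold with a saving when $H$ stays fixed. Let $g$ be completely multiplicative, with the $g(p)$ independent and uniform on the unit circle, and let $N=HK$. The expectation of $V(\cH_k,N)$ is $\sum_{n\leq N}\sum_f\lambda_f(n)^2/R_f$. By Petersson's formula the inner sum is asymptotic to $k/12$ for $n\leq k/100$. So the expectation is $\gg_HN^2$ for $K/2<k\leq K$, while $V(\cH_k,N)\ll N^2$ always. Consequently, for each large $K$, some such $g$ has $V(\cH_k,N)\gg_HN^2$ for a positive proportion of the weights.
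\end{rmk}

\begin{rmk}
By Lemma \ref{ls} and Proposition \ref{end}, the conclusion of Theorem \ref{main} holds for {\it every} single family $\cH_k$ when $N\geq k^{1+\delta}$. We have not been able to reach $N\geq Hk$ for every $k$. Our argument would do so given an analogue of Lemma \ref{pair} that saves a power at some length $k^{1-\delta}$. That amounts to a subconvex bound for $L(s,f\times f')$ when $f$ and $f'$ have the same weight. In that case the conductor drops to about $k^2$, and (\ref{bessel}) gives less than convexity.
\end{rmk}

\begin{center}
{\sc References}
\end{center}

\setlength{\parindent}{0pt}
\setlength{\parskip}{8pt}

[B-G-S] A. Balog, A. Granville and K. Soundararajan. Multiplicative functions in arithmetic progressions. {\it Ann. Math. Qu\'ebec} {\bf 37} (2013), 3--30.

[B-R] J. Bernstein and A. Reznikov. Subconvexity bounds for triple $L$-functions and representation theory. {\it Ann. of Math.} {\bf 172} (2010), 1679--1718.

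[B-K-Y] V. Blomer, R. Khan and M. Young. Distribution of mass of holomorphic cusp forms. {\it Duke Math. J.} {\bf 162} (2013), 2609--2644.

[D-I] J.-M. Deshouillers and H. Iwaniec. Kloosterman sums and Fourier coefficients of cusp forms. {\it Invent. Math.} {\bf 70} (1982), 219--288.

[D-K] W. Duke and E. Kowalski. A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations. {\it Invent. Math.} {\bf 139} (2000), 1--39.

[G-H-S] A. Granville, A. J. Harper and K. Soundararajan. A new proof of Hal\'asz's theorem, and its consequences. {\it Compositio Math.} {\bf 155} (2019), 126--163.

[H-L] J. Hoffstein and P. Lockhart. Coefficients of Maass forms and the Siegel zero. With an appendix by D. Goldfeld, J. Hoffstein and D. Lieman. {\it Ann. of Math.} {\bf 140} (1994), 161--181.

[I] H. Iwaniec. {\it Spectral methods of automorphic forms.} Second edition, Grad. Stud. Math. 53, Amer. Math. Soc., 2002.

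[I-K] H. Iwaniec and E. Kowalski. {\it Analytic number theory.} Colloq. Publ. 53, Amer. Math. Soc., 2004.

[J-L] H. Jacquet and R. P. Langlands. {\it Automorphic forms on ${\rm GL}(2)$.} Lecture Notes in Math. 114, Springer, 1970.

[K-M-T] O. Klurman, A. P. Mangerel and J. Ter\"av\"ainen. Multiplicative functions in short arithmetic progressions. {\it Proc. London Math. Soc.} {\bf 127} (2023), 366--446.

[K-M] E. Kowalski and P. Michel. Zeros of families of automorphic $L$-functions close to 1. {\it Pacific J. Math.} {\bf 207} (2002), 411--431.

[Ma] A. P. Mangerel. Divisor-bounded multiplicative functions in short intervals. arXiv:2108.11401.

[M-R] K. Matom\"aki and M. Radziwi\l\l. Multiplicative functions in short intervals. {\it Ann. of Math.} {\bf 183} (2016), 1015--1056.

[Sh] P. Shiu. A Brun--Titchmarsh theorem for multiplicative functions. {\it J. Reine Angew. Math.} {\bf 313} (1980), 161--170.

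[So] K. Sono. Criteria for the quasi-Riemann hypothesis for automorphic $L$-functions. arXiv:2612.41354.

[S-T] K. Soundararajan and J. Thorner. Weak subconvexity without a Ramanujan hypothesis. With an appendix by F. Brumley. {\it Duke Math. J.} {\bf 168} (2019), 1231--1268.

[V] A. Venkatesh. Sparse equidistribution problems, period bounds and subconvexity. {\it Ann. of Math.} {\bf 172} (2010), 989--1094.

\end{document}
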